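\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\gf}{\mathrm{GF}}
\newcommand{\GA}{\mathrm{GA}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\pd}{\mathrm{pod}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title{Infinite families of Steiner $t$-designs from $2$-transitive and regular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The usual way to construct a $t$-design is to prescribe a permutation group and select orbits of base blocks. We prove that, for a wide class of groups acting freely on $t$-subsets and for sufficiently many points, a Steiner system made of full orbits exists as soon as the corresponding linear equations have a solution in integers. It follows that there are Steiner systems with a $2$-transitive automorphism group for arbitrarily large $t$, and that there are infinitely many systems $S(5,6,q+1)$ invariant under $\PSL_2(q)$. It also follows that cyclic Steiner quadruple systems exist for all large admissible orders, and that every group of large order $v\equiv1\pmod{k(k-1)}$ has a $(v,k,1)$ difference family.
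\end{abstract}

\section{Introduction}

Let $\cP$ be a set of $v$ points and let $2\le t<k$. A family $\cB$ of $k$-subsets of $\cP$ is a $t$-$(v,k,\lambda)$ \emph{design} when each $t$-subset lies in precisely $\lambda$ of its members. For $\lambda=1$ it is a \emph{Steiner system} $S(t,k,v)$. Put
\[\kappa_i=\binom{k-i}{t-i}\quad(0\le i\le t),\qquad m=\mathrm{lcm}(\kappa_0,\dots,\kappa_t).\]
We call the subsets of sizes $t-1$, $t$ and $k$ \emph{faces}, \emph{edges} and \emph{blocks}. A \emph{graph} is a set of edges, and the \emph{degree} of a set is the number of edges of the graph containing it. A graph is \emph{divisible} if $\kappa_i$ divides the degree of every $i$-set, for all $i\le t$. A \emph{decomposition} of a graph is a family of blocks whose edges partition it.

The following theorem settles the existence of Steiner systems on many points when no symmetry is required (Keevash \cite{Kee}; Glock, K\"uhn, Lo and Osthus \cite{GKLO}).

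\begin{theorem}\label{thm:exist}
Given $t$ and $k$, there is $\varepsilon>0$ such that, for large $n$, every divisible graph on $n$ points in which all faces have degree at least $(1-\varepsilon)n$ has a decomposition.
\end{theorem}

In practice designs are found by fixing a permutation group $G$ on $\cP$ and taking the orbits of some \emph{base blocks} \cite{KM}. An orbit is \emph{full} if it has $|G|$ members. Tang \cite{Tang} studied how to get $3$-designs from a group that is only $2$-transitive, namely the group $\GA_1(q)$ of maps $x\mapsto ax+b$ of $\gf(q)$. He obtained $3$-$(q,q/2,q(q-4)/8)$ designs from Kasami APN functions, and the triple count behind his conjectured second Kasami family has since been proved in \cite{NMV}. Such designs depend on special identities and have very large index. For index one, Denniston \cite{Den} found systems $S(5,6,q+1)$ invariant under $\PSL_2(q)$ for a few small $q$, and computer searches added a few more \cite{GGM}.

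The aim of this paper is to decide when base blocks can be chosen so that the design is stronger than the group guarantees and has index one. Theorem \ref{thm:main} gives a necessary and sufficient condition for a wide class of groups and large $v$. We deduce the following.
\begin{itemize}
\item For each $t=2^b+1\ge3$ there are infinitely many $k$ for which $\GA_1(2^n)$ acts on an $S(t,k,2^n)$ for infinitely many $n$.
\item For all large prime powers $q\equiv83$ or $227\pmod{720}$, the group $\PSL_2(q)$ acts on an $S(5,6,q+1)$.
\item A cyclic $S(3,4,v)$ exists for all large $v\equiv2,4\pmod 6$.
\item Every group of large admissible order $v$ prime to $tm$ acts regularly on the points of an $S(t,k,v)$.
\end{itemize}

Section \ref{sec:char} states the characterization and collects the tools. Section \ref{sec:gen} contains the main new step, a sparse generating set for a lattice of orbits. Section \ref{sec:proof} completes the proof. Section \ref{sec:constr} presents three constructions and compares them with earlier ones, and Section \ref{sec:sum} concludes.

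\section{The characterization of the groups supporting Steiner systems}\label{sec:char}

Throughout, $t$, $k$ and a constant $c$ are fixed and $v\to\infty$. The word \emph{bounded} and the symbols $O,o,\Omega$ refer to estimates that depend only on $t,k,c$. \emph{With high probability} means with probability $1-o(1)$.

A \emph{vector} is an integer combination $x=\sum x(T)T$ of edges, and it is bounded if $\sum|x(T)|=O(1)$. We identify a graph with the sum of its edges, and extend degrees linearly to vectors. For a block $B$ let $\partial B$ be the sum of its edges. Let $\Lambda$ be the lattice spanned by all $\partial B$. The next result is due to Graver and Jurkat \cite{GJ} and Wilson \cite{Wil73}, and it holds for all $0\le t<k$.

\begin{theorem}\label{thm:GJW}
On a set of at least $k+t$ points, a vector lies in $\Lambda$ if and only if it is divisible. In particular, $mT\in\Lambda$ for every edge $T$.
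\end{theorem}

We also use the following theorem of Ehard, Glock and Joos \cite{EGJ}.

\begin{theorem}\label{thm:EGJ}
For $\delta\in(0,1)$ and $s\ge2$ there is $\epsilon>0$ with the following property for large $\Delta$. Take an $s$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$, and a set $E$ of at most $\exp(\Delta^{\epsilon^2})$ hyperedges. Take at most $\exp(\Delta^{\epsilon^2})$ nonnegative weight functions $\omega$ on $E$, each with $\omega(E)\ge\Delta^{1+\delta}\max\omega$. Then some matching has weight $(1\pm\Delta^{-\epsilon})\omega(E)/\Delta$ for every one of these $\omega$.
\end{theorem}

A permutation group $G$ on $\cP$ is called \emph{$(t,c)$-free} if it satisfies three conditions.
\begin{enumerate}
\item[(F1)] Every edge has trivial setwise stabilizer.
\item[(F2)] Every face has setwise stabilizer of order at most $c$. Every set $S$ with $1\le|S|\le t-2$ has stabilizer of order at most $c$ or orbit of size at least $v^{|S|}/c$.
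\item[(F3)] For distinct faces $f_1,f_2$, there are at most $c$ points $y\notin f_1\cup f_2$ such that $f_1\cup\{y\}$ and $f_2\cup\{y\}$ lie in the same orbit.
\end{enumerate}
Write $N_Gx=\sum_{g\in G}gx$. The major result of this paper is the following.

\begin{theorem}\label{thm:main}
Let $v$ be large in terms of $t,k,c$, and let $G$ be $(t,c)$-free. Let $H$ be a $G$-invariant graph in which every face has degree at least $v-\sqrt v$. Then the following are equivalent.

(1) $H$ has a decomposition that is a union of full orbits of $G$.

(2) $H\in N_G\Lambda$.
\end{theorem}

If $B_1,B_2,\dots$ are base blocks as in (1), then $H=N_G\sum\partial B_j$. So (1) implies (2). To prove the converse we need some lemmas. Until the end of Section \ref{sec:proof}, $G$ is $(t,c)$-free and $\cT$ is a set of representatives for its orbits on edges.

For a face $f$ and a set $X$ put $d_f(X)=|\{g\in G:f\subseteq gX\}|$. For a vector put $d_f(x)=\sum_T|x(T)|d_f(T)$. The \emph{load} of a family $\cX$ of sets or vectors, with repetitions allowed, is
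\[\load(\cX)=\max_f\sum_{X\in\cX}d_f(X).\]
The load is unchanged when members are replaced by their images under $G$. By (F2), a single bounded set has bounded load. The \emph{maximum degree} of a graph always refers to faces. For an invariant graph it equals the load of a set of orbit representatives. In particular a single orbit of edges has maximum degree $O(1)$.

We use the Chernoff bound in the following form. If $\xi_1,\xi_2,\dots\in[0,O(1)]$ are revealed in turn and have conditional means $\mu_1,\mu_2,\dots$, then for any fixed $C$, except with probability $v^{-C}$,
\begin{equation}\label{eq:chernoff}
\sum\xi_j\le2\sum\mu_j+O(\log v).
\end{equation}

If $Y$ is disjoint from $X$, the \emph{new edges} of $X\cup Y$ are those meeting $Y$. A set is \emph{clean} if its edges lie in distinct orbits. By (F1), a clean block has a full orbit.

\begin{lemma}\label{lem:clean}
Let $X$ be a bounded set and let $Y$ be a uniformly random set of a given bounded size, disjoint from $X$. With probability $1-O(1/v)$ the new edges lie in distinct orbits. The probability that some new edge lies in a given graph of maximum degree $d$ is $O(d/v)$. In particular, all but a proportion $O(1/v)$ of the blocks through any edge are clean.
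\end{lemma}
\begin{proof}
Choose the points of $Y$ in order, and consider a new edge in a given position. After all its points except one point $y\in Y$ are fixed, at most $d$ values of $y$ put it in the given graph.

Now consider two new edges. If some $y\in Y$ lies in only one of them, fix all other points and apply the same argument to the orbit of the other edge. Otherwise they are $f_1\cup\{y\}$ and $f_2\cup\{y\}$ with $y\in Y$ and $f_1\ne f_2$, and (F3) applies.
\end{proof}

\begin{lemma}\label{lem:load}
Let bounded sets $Y_1,Y_2,\dots$ be chosen in turn so that, given the earlier choices, $\Pr(Z\subseteq Y_j)\le Dv^{-|Z|}$ for all sets $Z$. For each $j$ let $\cX_j$ consist of $O(1)$ bounded sets of size at least $t-1$, determined by the earlier choices. Let $\cX$ be the union of the families $\cX_j$. Then with high probability the family of all $X\cup Y_j$ with $X\in\cX_j$ has load $O(D\,\load(\cX)+\log v)$.
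\end{lemma}
\begin{proof}
If $f\subseteq g(X\cup Y_j)$, then $S\subseteq gX$ and $f\setminus S\subseteq gY_j$ for some $S\subseteq f$. There are at most $v^{t-1-|S|}\load(\cX)$ pairs $(X,g)$ with $S\subseteq gX$. Hence the conditional means of the $d_f(X\cup Y_j)$ sum to at most $2^{t-1}D\,\load(\cX)$. Apply \eqref{eq:chernoff} to each $f$.
\end{proof}

\begin{lemma}\label{lem:greedy}
Let $X_1,X_2,\dots$ be bounded sets of size at least $t-1$ with load at most $d$. For each $j$ let $\cY_j$ be a family of at least $\gamma v^{s_j}$ sets $Y$ of bounded size $s_j$, disjoint from $X_j$, for which the new edges of $X_j\cup Y$ lie in distinct orbits. Suppose that $d+\log v=o(\gamma^2v)$. Then there is a process as in Lemma \ref{lem:load}, with $D=2/\gamma$, that with high probability chooses $Y_j\in\cY_j$ so that all new edges of all the $X_j\cup Y_j$ lie in distinct orbits.
\end{lemma}
\begin{proof}
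Choose $Y_j$ uniformly among the members of $\cY_j$ whose new edges avoid the orbits of the earlier new edges. If fewer than half the members qualify, stop, and let all remaining $Y_j$ be empty. By Lemma \ref{lem:load}, with high probability the orbits used have maximum degree $O(d/\gamma+\log v)=o(\gamma v)$. By Lemma \ref{lem:clean} they then exclude only $o(\gamma v^{s_j})$ sets, so the process has not stopped.
\end{proof}

Let $K_p$ be the random invariant graph that contains each orbit of edges independently with probability $p$. We always take $p=(\log v)^{-a}$ with $a\ge2$ constant.

\begin{lemma}\label{lem:random}
With high probability $K_p$ has maximum degree $O(pv)$. Next, fix an edge $T$ and a family of clean blocks through $T$. Count those that satisfy a condition depending only on which of their other edges lie in $K_p$. This count is within $v^{k-t-1/3}$ of its mean, except with probability $\exp(-\Omega(v^{1/3}))$.
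\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:chernoff}. For the second, one orbit affects $O(v^{k-t-1})$ of the blocks by Lemma \ref{lem:clean}. These effects sum to $O(v^{k-t})$, so their squares sum to $O(v^{2(k-t)-1})$. Apply the bounded differences inequality.
\end{proof}

\section{Sparse generators for the lattice of orbits}\label{sec:gen}

Let $\pi$ be the linear map sending an edge to its orbit, with values in the free $\Z/m\Z$-module on the orbits of edges. A \emph{reduction} is a linear map $r$ on vectors that commutes with $G$, such that $r(T)$ is bounded and $r(T)-T\in\Lambda$ for every edge $T$. Thus $r(\Lambda)\subseteq\Lambda$. Its \emph{cost} is the load of the family $(r(T))_{T\in\cT}$.

A \emph{sparse pair} $(r,\cW)$ consists of a reduction of cost at most $v(\log v)^{O(1)}$ and a family $\cW$ of bounded vectors in $\Lambda$ with load $o(v)$. A block $B$ is \emph{good} for the pair if $\pi r(\partial B)$ lies in the span of $\pi\cW$. Otherwise it is \emph{bad}. Goodness is invariant under $G$.

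We need the signed configurations of \cite{GJ}. Let $S=\{z_1,\dots,z_i\}$ and $S'=\{z_1',\dots,z_i'\}$ be disjoint ordered $i$-sets. Let $X$ contain $S$ and be disjoint from $S'$. For $J\subseteq\{1,\dots,i\}$, obtain $X^J$ from $X$ by replacing $z_j$ with $z_j'$ for all $j\in J$. Put $\pd(X)=\sum_J(-1)^{|J|}X^J$ and extend linearly. For a block $B$,
\begin{equation}\label{eq:pod}
\partial\,\pd(B)=\sum_{S\subseteq T\subseteq B}\pd(T),
\end{equation}
where $T$ runs over edges. Indeed, the edges containing neither $z_j$ nor $z_j'$ for some $j$ cancel in pairs. For $i=0$ the map $\pd$ is the identity.

\begin{lemma}\label{lem:levels}
For $0\le i\le t$ there is a sparse pair such that, for every set $S$ with $|S|\le i$, the proportion of bad blocks among the blocks through $S$ is $o(1)$.
\end{lemma}
\begin{proof}
We use induction on $i$. If $i\ge1$, let $(r,\cW)$ be the pair for $i-1$, and let $\delta=o(1)$ bound its proportions. If $i=0$, let $r$ be the identity and $\cW$ empty. In both cases we take $1/\log v\le\delta=o(1)$. We construct a new pair that works for all $i$-sets. It then works for smaller sets by averaging.

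\emph{Step 1: heavy sets.} For $i\ge1$, call an $i$-set \emph{heavy} if more than a proportion $\sqrt\delta$ of the blocks through it are bad. For $i=0$, call the empty set heavy. By Markov's inequality, at most a proportion $\sqrt\delta$ of the $i$-sets through any smaller set are heavy. So for any $i$-set $S$, only a proportion $O(\sqrt\delta)$ of the edges or blocks through $S$ contain a heavy set other than $S$.

If there is no heavy set we are done. Otherwise, for $i\ge1$, all $i$-sets have stabilizer of order at most $c$. This is given for $i\ge t-1$. For $i\le t-2$, a heavy set has an orbit of size $o(v^i)$, so (F2) gives $|G|=o(v^i)$, and the second alternative in (F2) never occurs.

\emph{Step 2: the partners $S'$.} Choose one set from each orbit of heavy sets, and call these sets \emph{leaders}. Let $i\ge1$, let $S$ be a leader, and let $S'$ be an ordered $i$-set disjoint from it. Call a block $B\supseteq S$ \emph{tame} if, for every $g$ in the stabilizer of $S$, the block $gB$ avoids $S'$ and $(gB)^J$ is good for all $J\ne\emptyset$.

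For random disjoint $B$ and $S'$, the block $B^J$ is uniform among the blocks that meet $S$ in a certain proper subset. So it is bad with probability $O(\delta)$. Hence, for at least half of the choices of $S'$, all but a proportion $O(\delta)$ of the blocks through $S$ are tame. Pick $S'$ uniformly among these choices, independently for each leader.

Fix an $i$-set $S_0$ and a set $J$. For each $S_1\subseteq S_0$ of size $i-|J|$ there are at most $cv^{|J|}$ pairs $(S,g)$ with $S$ a leader and $S_1\subseteq gS$. Therefore the expected number of pairs with $gS^J=S_0$ is $O(1)$. Each leader contributes at most $c$ pairs. By \eqref{eq:chernoff} we can fix the partners so that this number is $O(\log v)$ for all $S_0$ and $J$. Applying this to the $i$-subsets $S_0$ of a fixed edge, we get the following.
\begin{itemize}
\item[$(*)$] Each orbit of edges contains $T^J$ for only $O(\log v)$ triples $(S,T,J)$, where $S$ is a leader and $T\supseteq S$ is an edge avoiding $S'$.
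\end{itemize}
Use $G$ to extend the notion of a tame block to all heavy sets. For $i=0$ call every block tame.

The \emph{items} of a leader $S$ are the edges through $S$ if $i\ge1$, and the orbits of edges if $i=0$. Let $n$ be their number. In both cases $\pi r\,\pd(T)$ depends only on the item of $T$, and $(*)$ holds with $T$ running over items.

\emph{Step 3: the new reduction.} Call an edge $T$ \emph{active} if it contains exactly one heavy set $S$, and at least half of the blocks through $T$ are tame for $S$. All but a proportion $O(\sqrt\delta)$ of the edges through a heavy set are active.

Choose $a$ so large that $p(\log v)^2\,\mathrm{cost}(r)=o(v)$. With high probability $K=K_p$ has maximum degree $O(pv)$ and the three properties below. Fix such a $K$.
\begin{enumerate}
\item[(a)] Each active $T$, with heavy subset $S$, lies in $\Omega(p^{\kappa_i-1}v^{k-t})$ clean tame blocks whose other edges through $S$ all lie in $K$.
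\item[(b)] Let $i<t$, let $T'$ be an edge and let $S$ be an $i$-subset of $T'$. Then $T'$ lies in $O(p^{\kappa_i-2}v^{k-t})$ clean blocks having at least $\kappa_i-2$ of their other edges through $S$ in $K$.
\item[(c)] The vectors $r(T^J)$ have load $o(v/\log v)$. Here $S$ runs over the leaders, $T$ over the items of $S$ that lie in $K$ and avoid $S'$, and $J$ over all sets.
\end{enumerate}
Parts (a) and (b) follow from Lemma \ref{lem:random}. For (c), fix a face. Each orbit of edges contains $O(1)$ items of leaders, so its presence in $K$ contributes $O(1)$ to the load at this face. By $(*)$ the possible contributions sum to $O(\mathrm{cost}(r)\log v)$. Now apply \eqref{eq:chernoff}.

For each active $T\in\cT$ choose a block $C_T$ as in (a), uniformly and independently, and put $C_{gT}=gC_T$. This is well defined by (F1). By (a), (b) and \eqref{eq:chernoff}, we can fix the choices so that two more properties hold.
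\begin{enumerate}
\item[(d)] Each edge lies in $C_T$ for $O(p^{-\kappa_i})$ active edges $T$.
\item[(e)] If $S$ is heavy, each edge $T'\supseteq S$ lies in $C_T$ for $O(1/p)$ active edges $T\supseteq S$ other than $T'$.
\end{enumerate}
Here each orbit of active edges contributes at most one to either count, because $C_T$ is clean. Define
\[r'(T)=\begin{cases}r(T-\partial C_T)&\text{if $T$ is active},\\ r(T)&\text{otherwise}.\end{cases}\]
This is a reduction, and by (d) its cost is $O(p^{-\kappa_i}\mathrm{cost}(r))$.

\emph{Step 4: the new generators.} Let $S$ be a leader. Call a block $B\supseteq S$ \emph{typical} if it is tame, contains no other heavy set, and has all its edges through $S$ active. All but a proportion $O(\sqrt\delta)$ of the blocks through $S$ are typical. For such a block put
\[\widetilde B=B-\sum_{S\subseteq T\subseteq B}C_T,\]
and let $y_B$ be the part of $\partial\widetilde B$ on edges through $S$. Then $y_B$ is bounded and supported in $K$, and $r'(\partial B)=r(\partial\widetilde B)$. By \eqref{eq:pod}, $\pd(y_B)=\partial\,\pd(\widetilde B)\in\Lambda$. Every block of $\widetilde B$ is tame, so $\pd(\widetilde B)-\widetilde B$ is a combination of good blocks. Thus
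\begin{equation}\label{eq:link}
\pi r'(\partial B)\equiv\pi r\,\pd(y_B)\quad\text{modulo the span of }\pi\cW.
\end{equation}

If $i=t$, then $y_B=0$, and we keep $\cW$. Suppose that $i<t$. View $y_B$ as an element of $(\Z/m\Z)^{\text{items}}$. Go through the typical blocks in any order. Select $B$ if $y_B$ is not in the span of the vectors already selected and involves no saturated item. Here an item is \emph{saturated} once it has occurred in $\lceil\log v\rceil$ selected vectors. Occurrences are counted before any cancellation within an item.

Only $O(pn)$ items lie in $K$, and each selection at least doubles the size of the span. So $O(pn)$ blocks are selected, and $O(pn/\log v)$ items become saturated. By (e), the proportion of edges $T\supseteq S$ for which another edge of $C_T$ belongs to a saturated item is $O(1/\log v)$. Hence, apart from a proportion $O(1/\log v)$ of the blocks through $S$, every typical $B$ has $y_B$ in the final span.

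Form $\cW'$ by adding to $\cW$ the vectors $r\,\pd(y_B)$, for all leaders and all selected $B$. By (c) and the saturation rule, the load added is $o(v)$. So $(r',\cW')$ is sparse. By \eqref{eq:link}, all but a proportion $o(1)$ of the blocks through a leader, and hence through any heavy set, are good for it.

Finally, $r'(\partial B)=r(\partial B)$ if $B$ contains no heavy set. So the proportion of bad blocks through any other $i$-set is $O(\sqrt\delta)$.
\end{proof}

\begin{lemma}\label{lem:allgood}
There is a sparse pair for which every block is good.
\end{lemma}
\begin{proof}
Take the pair of Lemma \ref{lem:levels} with $i=t$. We show by induction that its conclusion also holds for $i=t+1,\dots,k$. Let $|S|=i>t$, and choose a random block $B\supseteq S$ and a random $S'$ disjoint from $B$. The right side of \eqref{eq:pod} is zero. So $B$ is good whenever all $B^J$ with $J\ne\emptyset$ are good, and by induction this has probability $1-o(1)$. For $i=k$ the only block through $S$ is $S$ itself, so it is good.
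\end{proof}

\begin{proposition}\label{prop:gen}
For a suitable constant $a$, with high probability there is a family $\cQ$ of blocks with load $o(v)$ and the following property. For every graph $L\subseteq K_p$ with $L\in N_G\Lambda$, some subfamily $\cQ_L$ satisfies
\begin{equation}\label{eq:QL}
\sum_{B\in\cQ_L}\pi\partial B=\sum_{T\in\cT\cap L}\pi T.
\end{equation}
\end{proposition}
\begin{proof}
Take $(r,\cW)$ from Lemma \ref{lem:allgood}. Add to $\cW$ the vectors $T-r(T)$ for $T\in\cT\cap K_p$. For large $a$ the load is still $o(v)$, by \eqref{eq:chernoff}. Let $L=N_Gx$ with $x\in\Lambda$. By (F1) the right side of \eqref{eq:QL} is $\pi x$. Since $r$ commutes with $G$,
\[\pi x=\pi r(x)+\sum_{T\in\cT\cap L}\pi(T-r(T)).\]
All blocks are good, so this lies in the span of $\pi\cW$.

It remains to replace $\cW$ by blocks. For $w\in\cW$ let $X$ be the union of its edges, and choose a random $(k+t)$-set $Y$ disjoint from $X$. We claim that $w$ is an integer combination of vectors $\partial B$, where each $B$ lies in $T\cup Y$ for some edge $T$ of $w$.

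Work through $i=t,t-1,\dots,0$. Suppose that the current remainder lies in $\Lambda$, that its edges lie in such sets $T\cup Y$, and that they meet $X$ in at most $i$ points. For an $i$-set $S\subseteq X$, delete $S$ from the edges through $S$. The result is a vector on $Y$ that is divisible for the parameters $(t-i,k-i)$. By Theorem \ref{thm:GJW} we can cancel it with blocks $B$ such that $S\subseteq B\subseteq S\cup Y$. Their other edges meet $X$ in fewer than $i$ points. This proves the claim.

Let $\cQ$ contain $m$ copies of every block in each of the sets $T\cup Y$. Its load is $o(v)$ by Lemma \ref{lem:load}.
\end{proof}

\section{The proof of the characterization}\label{sec:proof}

We follow the absorption scheme of \cite{DP,Kee2}. The anti-edges, the chains and the private absorbers in the next lemma are adapted from Delcourt and Postle \cite{DP}. Let $H$ be as in Theorem \ref{thm:main}.

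By Lemmas \ref{lem:clean} and \ref{lem:random} we can fix an outcome of $K_p$ that satisfies Proposition \ref{prop:gen} and has two further properties. The graph $R=K_p\cap H$ has maximum degree $O(pv)$. Every edge lies in $\Omega(p^{\kappa_0-1}v^{k-t})$ clean blocks whose other edges are in $R$.

\begin{lemma}\label{lem:absorber}
There is an invariant graph $A\subseteq H\setminus R$ of maximum degree $o(v)$ such that $A\cup L$ has a decomposition into full orbits for every graph $L\subseteq R$ with $L\in N_G\Lambda$.
\end{lemma}
\begin{proof}
An \emph{anti-edge} on an edge $T$ is a graph $\partial(T\cup Y)-T$, where $Y$ is a $(k-t)$-set disjoint from $T$. It is congruent to $-T$ modulo $\Lambda$. We create the following anti-edges.
\begin{itemize}
\item For each $B\in\cQ$, one on each edge of $B$. These are called \emph{ports}.
\item For each $T\in\cT\cap R$, exactly $m$ on $T$. One is the \emph{key}, and the other $m-1$ are ports.
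\item For each $T\in\cT$, list the ports on edges in the orbit of $T$ as $I_1,\dots,I_n$. For $1\le s\le n$ create an ordered set $D_s$ of $m$ anti-edges on $T$, and put $D_0=\emptyset$.
\end{itemize}
Their base edges have load $o(v)$. By Lemmas \ref{lem:clean} and \ref{lem:greedy}, with $\gamma$ constant, we can choose them so that all their edges lie in distinct orbits inside $H\setminus R$.

The following graphs are called \emph{pieces}.
\begin{enumerate}
\item[(i)] For $B\in\cQ$, the union of its ports.
\item[(ii)] For $T\in\cT\cap R$, the union of its key and its $m-1$ ports.
\item[(iii)] For $T\in\cT\cap R$, the edge $T$ together with its key.
\item[(iv)] For $T\in\cT$ and each $s$, the union of any subfamily of $D_{s-1}\cup\{I_s\}\cup D_s$ of size divisible by $m$. Here $I_s$ is first moved by $G$ to an anti-edge on $T$.
\end{enumerate}
Every piece lies in $\Lambda$, and every anti-edge occurs in $O(1)$ pieces. The point set of a piece is $B$ or $T$ together with images of boundedly many of the sets $Y$. Add these sets in the order in which they were chosen, applying Lemma \ref{lem:load} each time. It follows that we may take the point sets of the pieces to have load $o(v)$.

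Let $F$ be a piece with point set $X$. By Theorem \ref{thm:exist} there is a Steiner system on a large but bounded superset of $X$. Delete the blocks that contain an edge inside $X$, and let $A_F$ be the graph covered by the others. Then $A_F$ has a decomposition. So does $A_F\cup F$, by Theorem \ref{thm:exist}, because it is divisible and nearly complete. By Lemma \ref{lem:greedy} we can place the extra points of all the $A_F$ in $\cP$ so that their edges lie in distinct, previously unused orbits inside $H\setminus R$. Let $A$ be the union of all images of the anti-edges and the graphs $A_F$. Its maximum degree is $o(v)$ by Lemma \ref{lem:load}.

Given $L$, choose piece (i) for each $B\notin\cQ_L$, piece (ii) for each $T\notin L$, and piece (iii) for each $T\in L$. Call the remaining ports \emph{open}. Consider the list $I_1,\dots,I_n$ of some $T\in\cT$. By \eqref{eq:QL}, the number of open ports in it is congruent modulo $m$ to $1+(m-1)$ if $T\in L$, and to $0$ otherwise.

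Let $e_s\in\{0,\dots,m-1\}$ be the number of open ports among $I_1,\dots,I_s$, reduced modulo $m$. Then $e_0=e_n=0$. For each $s$ choose the piece (iv) formed by the last $e_{s-1}$ members of $D_{s-1}$, the port $I_s$ if it is open, and the first $m-e_s$ members of $D_s$.

The chosen pieces contain exactly one edge from each orbit in $L$ and from each orbit used by an anti-edge. Decompose $A_F\cup F$ for each chosen $F$, and $A_F$ for every other $F$. The resulting blocks contain exactly one edge from each orbit in $A\cup L$. By (F1) they are the required base blocks.
\end{proof}

The next lemma uses the regularity boosting of \cite{GKLO}.

\begin{lemma}\label{lem:nibble}
There is a constant $\eta>0$ with the following property. Let $H'$ be an invariant graph in which all faces have degree $v-o(v)$. Then $H'$ can be decomposed into full orbits after the removal of an invariant graph of maximum degree at most $v^{1-\eta}$.
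\end{lemma}
\begin{proof}
Put $\beta=\binom v{k-t}$. For $T\in H'$ let $b(T)$ and $z(T)$ count the clean sets of sizes $k$ and $k+t$ that contain $T$ and have all their edges in $H'$. By Lemma \ref{lem:clean}, $b(T)=(1-o(1))\beta$ and $z(T)=\Omega(v^k)$. For each set $Z$ counted by $z(T)$, Theorem \ref{thm:GJW} gives a rational combination $\psi_{Z,T}$ of blocks in $Z$, with bounded coefficients, such that $\partial\psi_{Z,T}=T$. Give each clean block $B$ of $H'$ the weight
\[\frac12+\frac12\sum_{T\in H'}\frac{\beta-b(T)}{z(T)}\sum_Z\psi_{Z,T}(B).\]
There are $O(v^t)$ nonzero terms, so this weight is $\frac12+o(1)$. The weights through each edge sum to $\beta/2$. Both facts remain true after the weights are averaged over $G$.

Keep each orbit of blocks independently, with its weight as the probability. Distinct clean blocks through an edge lie in distinct orbits. So by the Chernoff bound we may assume that every edge of $H'$ lies in $(1\pm v^{-1/3})\beta/2$ kept blocks.

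Form a hypergraph whose vertices are the orbits of edges in $H'$. Each kept orbit of blocks gives a hyperedge, consisting of its $\kappa_0$ orbits of edges and one extra private vertex. The degrees are at most $\Delta=(1+v^{-1/3})\beta/2$, and the codegrees are $O(v^{k-t-1})$. For each face $f$, weight a hyperedge by the number of edges through $f$ that it covers. These weights are bounded, and their sum is $(1-O(v^{-1/3}))\Delta$ times the degree of $f$. Theorem \ref{thm:EGJ} with $\delta=1/(2k)$ gives a matching that covers all but $v^{1-\eta}$ of the edges through each face.
\end{proof}

\begin{proof}[\textbf{The proof of Theorem \ref{thm:main}}]
Assume (2). Apply Lemma \ref{lem:nibble} to $H\setminus(R\cup A)$, and let $L_0$ be the graph left uncovered. The edges of $\cT\cap L_0$ have load at most $v^{1-\eta}$. By Lemma \ref{lem:greedy} with $\gamma=\Omega(p^{\kappa_0-1})$, they extend to blocks whose other edges lie in distinct orbits inside $R$. Add the orbits of these blocks.

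The uncovered graph is now $A\cup L$ with $L\subseteq R$. The covered graph lies in $N_G\Lambda$. So does $H$ by assumption, and so does $A$ by Lemma \ref{lem:absorber} applied to the empty graph. Therefore $L\in N_G\Lambda$, and Lemma \ref{lem:absorber} completes the decomposition.
\end{proof}

\section{Three constructions of Steiner systems}\label{sec:constr}

We first give two lemmas for checking the hypotheses of Theorem \ref{thm:main}. Write $\mathbf 1$ for the graph of all edges.

\begin{lemma}\label{lem:free}
Let $G$ be a regular group with $t\ge2$, or $\GA_1(q)$ with $t\ge3$, or $\PSL_2(q)$ on the projective line with $t\ge5$. If $G$ satisfies (F1), then it is $(t,c)$-free with $c$ depending only on $t$.
\end{lemma}
\begin{proof}
In the three cases an element is determined by its values at $1$, $2$ and $3$ points respectively, and $G$ is transitive on the sets of each smaller size. This gives (F2).

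For (F3), let $g(f_1\cup\{y\})=f_2\cup\{y\}$. Then $g\ne1$, and $y$ is fixed by $g$ or lies in $g^{-1}f_2$. So it suffices to bound the number of such $g$. If $gy=y$, then $gf_1=f_2$ and (F2) applies. Otherwise $gz=y$ and $gy=z'$ for some $z\in f_1$ and $z'\in f_2$. Thus
\[g(f_1\setminus\{z\})=f_2\setminus\{z'\},\qquad g^2z=z'.\]
The first equation leaves $O(1)$ choices for $g$, except in two cases. If $G$ is regular and $t=2$, then $|G|$ is odd by (F1), so $g^2$ determines $g$. If $G=\GA_1(q)$ and $t=3$, then $g(x)=\alpha(x-w)+w'$ with $w,w'$ given and $w\ne z$. Now $g^2z=z'$ is a quadratic equation in $\alpha$ with leading coefficient $z-w\neq0$.
\end{proof}

\begin{lemma}\label{lem:sylow}
Let $G$ satisfy (F1). Suppose that for every prime $\ell\mid m$ there are a Sylow $\ell$-subgroup $P$ and an integer $u$ prime to $\ell$ with $u\mathbf 1\in N_P\Lambda$. Then $\mathbf 1\in N_G\Lambda$. The hypothesis at $\ell$ holds in each of the following cases.

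(1) $\ell\nmid|G|$ and $\mathbf 1$ is divisible.

(2) $\ell\nmid\binom{v-t}{k-t}$ and no element of order $\ell$ fixes a block.
\end{lemma}
\begin{proof}
The integers $u$ with $u\mathbf 1\in N_G\Lambda$ form an ideal. It contains $m$, by (F1) and Theorem \ref{thm:GJW}. If $u\mathbf 1=N_Px$, then $N_Gx=[G:P]u\mathbf 1$. So no prime divides all members of the ideal.

In case (1), $P$ is trivial. In case (2), $P$ acts freely on the blocks, and $\sum_B\partial B=\binom{v-t}{k-t}\mathbf 1$.
\end{proof}

\subsection{The first construction: Steiner systems from general affine groups}

\begin{theorem}\label{thm:GA}
Let $t=2^b+1$ with $b\ge1$. Let $k>t$ be odd, with $\gcd(k(k-1),t-2)=1$, and suppose that $2^b$ does not occur in the binary expansion of $k-t$. Let $e$ be the order of $2$ modulo the odd part of $(k!)^2$. Then for all large $n\equiv b\pmod e$ there is an $S(t,k,2^n)$ invariant under $\GA_1(2^n)$.
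\end{theorem}
\begin{proof}
Put $v=2^n$. For each odd prime $\ell\le k$ we have $v-t\equiv-1$ modulo a power of $\ell$ that exceeds $k$. Also $v-t=(2^n-1)-2^b$. By Lucas's theorem, no prime $\ell\le k$ divides $\binom{v-t}{k-t}$.

The involutions are translations, so they fix no set of odd size. An element of odd prime order $\ell$ has exactly one fixed point, so the sets it fixes have size congruent to $0$ or $1$ modulo $\ell$. If $\ell>k$, this excludes the sizes $t$ and $k$. If $\ell\le k$, then $\ell\mid v-1$ gives $\ell\mid t-2$, and these sizes are again excluded. So the group acts freely on edges and on blocks. Apply Lemmas \ref{lem:free} and \ref{lem:sylow} and Theorem \ref{thm:main}.
\end{proof}

The conditions hold for $k=t+2j(t-1)(t-2)$ with any $j\ge1$. For $t=3$ they say that $k\equiv3\pmod4$. Case (1) of Lemma \ref{lem:sylow} can give a better range of $n$. For example, it gives a $\GA_1(2^n)$-invariant $S(3,7,2^n)$ for all large $n\equiv1\pmod{12}$, with $(2^n-2)/210$ base blocks.

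\subsection{The second construction: Steiner $5$-designs from projective groups}

\begin{theorem}\label{thm:PSL}
For all large prime powers $q\equiv83$ or $227\pmod{720}$ there is an $S(5,6,q+1)$ that is a union of full orbits of $\PSL_2(q)$.
\end{theorem}
\begin{proof}
Here $m=60$, and $v=q+1$ satisfies $v\equiv4\pmod{16}$ and $v\equiv3\pmod9$. Also $q\equiv\pm2\pmod5$, so $5\nmid|G|$. A point stabilizer has order $q(q-1)/2$, which is prime to $6$. Thus elements of order $2$ or $3$ fix no point. Elements of prime order at least $7$ fix at most two points. This gives (F1).

We check Lemma \ref{lem:sylow}. We have $\sum_B\partial B=(v-5)\mathbf 1$ and $\gcd(v-5,60)=1$. Hence $\mathbf 1$ is divisible, which settles $\ell=5$.

For $\ell=2,3$, the Sylow subgroup $P$ acts freely on the points. Split $\cP$ into $|P|$ parts of size $n=v/|P|$ that $P$ permutes regularly. Write $[a_1a_2\cdots]$ for the sum of all sets with $a_j$ points in the $j$th part, and call this a \emph{type}. The types of blocks that have trivial stabilizer in $P$ together contribute an element of $N_P\Lambda$ to $(v-5)\mathbf 1$.

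If $\ell=3$, then $|P|=3$ and $n\equiv1\pmod3$. The only other type is $[222]$, and $\partial[222]=(n-1)N_P[122]$. As $60\mid20(n-1)$, we get $20(v-5)\mathbf 1\in N_P\Lambda$.

If $\ell=2$, then $P$ is a Klein four-group and $n\equiv1\pmod4$. No type of size $6$ is fixed by two involutions, and by symmetry it suffices to treat the involution $(12)(34)$ of the parts. It fixes $[3300]$, $[0033]$, $[2211]$ and $[1122]$. These contribute $N_Py$, where
\[y=(n-2)[2300]+n[2210]+(n-1)[1211].\]
Modulo $4$, the vector of degrees of the $4$-sets in $y$ is $((n-2)^2+n^2)[2200]\equiv2[2200]$. So all $4$-sets have even degree, and by summing so does the empty set. Three times the degree of a pair is the sum of the degrees of the $4$-sets through it. A pair lies in $\binom n2$, $(n-1)^2$ or $0$ sets of type $[2200]$, and these numbers are even. So every pair has degree divisible by $4$. Hence $15y$ is divisible, and $15(v-5)\mathbf 1\in N_P\Lambda$.

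The result follows from Lemma \ref{lem:free} and Theorem \ref{thm:main}.
\end{proof}

By Dirichlet's theorem there are infinitely many such $q$. For them $\PSL_2(q)$ is $2$-transitive and $3$-homogeneous.

\subsection{The third construction: Steiner systems from regular groups}

\begin{theorem}\label{thm:regular}
Fix $k>t\ge2$. Let $v$ be large and prime to $tm$, with $\kappa_i\mid\binom{v-i}{t-i}$ for all $i$. Then every group of order $v$ acts regularly on the points of some $S(t,k,v)$, with all orbits of blocks full. In particular, every group of large order $v\equiv1\pmod{k(k-1)}$ has a $(v,k,1)$ difference family.
\end{theorem}
\begin{proof}
The stabilizer of an edge has order dividing both $t$ and $v$, so (F1) holds. Apply Lemma \ref{lem:free}, case (1) of Lemma \ref{lem:sylow}, and Theorem \ref{thm:main}. For $t=2$ the base blocks form a difference family, and $v\equiv1\pmod{k(k-1)}$ implies the hypotheses.
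\end{proof}

A design is \emph{cyclic} if it is invariant under the regular group $\Z_v$. The next theorem needs some orbits that are not full.

\begin{theorem}\label{thm:SQS}
A cyclic $S(3,4,v)$ exists for all large $v\equiv2,4\pmod6$.
\end{theorem}
\begin{proof}
Let $G=\Z_v$ and $h=v/2$. Condition (F1) holds because $3\nmid v$, and $m=12$. The orbits that are not full are those of the blocks $\{0,h,a,a+h\}$ with $1\le a\le v/4$. A block fixed by the translation by $h$ is determined by any of its edges, so no two such blocks share an edge. Let $s_a$ be the graph covered by the $a$th orbit.

All congruences between vectors below are modulo $N_G\Lambda$. For $a<v/4$ we have $2s_a\equiv0$. If $4\mid v$, then $4s_{v/4}\equiv0$ and $v-3\equiv1\pmod4$. Summing over all blocks therefore gives
\[(v-3)\mathbf 1\equiv\sum_a s_a\equiv(v-3)\sum_a s_a.\]
As $v-3$ is prime to $12$, it follows that $\mathbf 1\equiv\sum_a s_a$.

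We claim that $s_{b+1}\equiv s_{b-1}$ when $2\le b<v/4-1$. Write disjoint unions as products, and use a bar for translation by $h$. Put $O_x=\{x,x+h\}$, $\alpha=\{0\}-\{1\}$ and $\beta=\{b\}-\{b+1\}$. Let $z$ be a singleton outside $O_0\cup O_1\cup O_b\cup O_{b+1}$, and set
\[y=(O_0-O_1)\beta+\alpha(O_b-O_{b+1})+z\bar\alpha\beta-\bar z\alpha\bar\beta.\]
The vector of degrees of the pairs in $y$ is $2\alpha\beta+2\bar\alpha\beta$, and all smaller sets have degree zero. So $y\in\Lambda$. The last two terms of $y$ cancel under $N_G$, and $N_Gy=2s_b-s_{b+1}-s_{b-1}$. This proves the claim.

Thus $\mathbf 1$ is congruent to the sum of some of $s_1$, $s_2$ and, if $4\mid v$, $s_{v/4}$. Put the corresponding orbits in the design. The remaining graph lies in $N_G\Lambda$, and its faces have degree $v-O(1)$. Theorem \ref{thm:main} decomposes it.
\end{proof}

\subsection{A comparison with other constructions}

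Theorem \ref{thm:exist} and its later proofs \cite{DP,Kee2} prescribe no automorphisms. Proposition \ref{prop:gen} plays the role of the integral absorber of Keevash \cite{Kee2}, and the greedy selection with saturation in Step 4 of Lemma \ref{lem:levels} comes from there. That argument goes on to use random permutations of the points, which do not respect $G$. Lemma \ref{lem:levels} replaces them by corrections at sets of increasing size, in the spirit of the local-to-global arguments for cosystolic expansion \cite{EK}.

The designs of \cite{Tang} are explicit and have one base block, but their index is of order $q^2$. Theorem \ref{thm:GA} uses the same group and reaches index one and unbounded $t$. For $t=3$, affine geometries over $\gf(2)$ and inversive geometries give classical $2$-transitive Steiner systems. For $t\ge4$ we know of only finitely many earlier nontrivial examples with a $2$-transitive group, such as the Witt designs and the systems of \cite{Den,GGM}. Theorem \ref{thm:PSL} shows that Denniston's method succeeds infinitely often.

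The existence of cyclic Steiner quadruple systems is an old problem, surveyed in \cite{HP}. See \cite{MS} for the approach through K\"ohler graphs. We are not aware of an earlier result covering all large admissible orders. Difference families with $\lambda=1$ were obtained by Wilson \cite{Wil72} for every $k$ in the additive groups of large fields. Cyclic Steiner $2$-designs were determined for $k=3$ by Peltesohn \cite{Pel} and for $k=4$ by Zhang, Feng and Wang \cite{ZFW}.

\section{Summary and concluding remarks}\label{sec:sum}

This paper makes three contributions.
\begin{itemize}
\item For $(t,c)$-free groups of large degree, it shows that a Steiner system made of full orbits exists if and only if an integer solution exists.
\item It shows that Steiner systems with a $2$-transitive group exist for arbitrarily large $t$, and that infinitely many $S(5,6,q+1)$ admit $\PSL_2(q)$.
\item It settles, for large orders, the existence of cyclic Steiner quadruple systems and of $(v,k,1)$ difference families in arbitrary groups.
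\end{itemize}

The proofs are probabilistic. They give no formula for the base blocks, and we have not estimated how large $v$ must be. Condition (F1) excludes even $t$ for $2$-transitive groups. It remains open here to allow edges with nontrivial stabilizers, and to treat orbits that are not full in general. The latter would be needed to extend Theorem \ref{thm:PSL} to all large $q\equiv23,47\pmod{60}$.

\end{document}
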